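\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem*{mainthm}{Main Theorem}
\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Jacobi Diagrams and Root Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

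\begin{abstract}
We prove that in every fixed loop order almost all Vassiliev knot invariants
come from simple Lie algebras. The weight systems of the simply laced simple
Lie algebras of rank $g$ map the space of connected Jacobi diagrams with $g$
loops and $l$ legs to the sum of their spaces of invariant polynomials of
degree $l$, and the kernel and cokernel of this map have dimension
$O(l^{g-2})$. This gives the exact asymptotics of the number of primitive
invariants in each loop order. It also shows that the invariants which detect
orientation have density zero, and that $E_6$, $E_7$, $E_8$ each supply a
positive proportion of the invariants of loop order $6$, $7$, $8$.

The proof rests on a classification of the solutions of the IHX relation on
graphs marked by a lattice, with values in a generic $GL_g(\Z)$-module. These
solutions turn out to be indexed by the root systems of types $A$, $D$, $E$.
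\end{abstract}
\maketitle

\section{Introduction}

Every Lie algebra with an invariant inner product produces knot invariants of
finite type. In this paper we determine, in each loop order, how large a part
of all such invariants is obtained in this way.

By Kontsevich's theorem~\cite{Ko,BN}, rational Vassiliev invariants are
described by linear functionals on the algebra $\CA$ of chord diagrams. Hinich
and Vaintrob~\cite{HV} identified $\CA$ with the enveloping algebra of a
universal Lie algebra in a tensor category. The corresponding symmetric algebra
is the algebra $\CB$ of Jacobi diagrams. Thus every Vassiliev invariant comes
from a Lie algebra of some kind. But the universal Lie algebra is built out of
the diagrams themselves, and one would like to know how far it is from the Lie
algebras of Killing and Cartan.

Bar-Natan~\cite{BN} conjectured that ordinary Lie algebras give all Vassiliev
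invariants. This holds up to order $12$ (Kneissler~\cite{Kn}). However,
Vogel~\cite{Vo} found invariants which do not come from semisimple Lie algebras
or superalgebras; see also Lieberum~\cite{Li}. These results do not say whether
such invariants are the rule or the exception.

The algebra $\CB$ is freely generated by the spaces $\CB^g_l$ of connected
diagrams with first Betti number $g$ (the \emph{loop order}) and $l$ legs. For
$g=2,3$ their dimensions were found by Dasbach~\cite{Da2,Da3} and by Moskovich
and Ohtsuki~\cite{MO}. Vassiliev invariants detect the orientation of a knot if
and only if $\CB^g_l\ne0$ for some $g$ and some odd $l$. These odd spaces vanish
for $g\le3$ by~\cite{MO}, and Kuperberg~\cite{Ku} recently proved that they
vanish for $g=4$.

A simple Lie algebra $\fg$ gives a map
$W_\fg:\CB^g_l\to S^l(\fg)^{\Aut\fg}$, its weight system. For even $l$ and
$\fg$ of rank $g$, the dimension of the target grows as $l^{g-1}$. Our main
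result concerns all loop orders.

\begin{mainthm}
Fix $g\ge2$, and let $\fg$ run over the split simply laced simple Lie algebras
of rank $g$. The kernel and the cokernel of the map
$$
(W_\fg):\ \CB^g_l\longrightarrow\bigoplus_{\fg}S^l(\fg)^{\Aut\fg}
$$
have dimension $O(l^{g-2})$ as $l\to\infty$.
\end{mainthm}

So Bar-Natan's conjecture is asymptotically true in every loop order, and at
most three Lie algebras are needed for each order. In particular, for even $l$
$$
\dim\CB^g_l=\Bigl(\sum_\Phi\frac{2}{|\Aut\Phi|}\Bigr)\frac{l^{g-1}}{(g-1)!}
+O(l^{g-2}),
$$
where $\Phi$ runs over the irreducible simply laced root systems of rank $g$.
For odd $l$ we get $\dim\CB^g_l=O(l^{g-2})$. The theorem is asymptotic: its
constants depend on $g$, and it does not assert that the odd spaces vanish.
\medskip

The root systems are not put into the proof by hand. A functional on $\CB^g_l$
is a $GL_g(\Z)$-equivariant function on trivalent graphs $X$ equipped with an
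isomorphism $H^1(X;\Z)\simeq\Z^g$. It takes values in polynomials of degree $l$
and satisfies the IHX relation. Modulo spaces of dimension $O(l^{g-2})$, the
polynomials form what we call a \emph{generic} module. Such a module is, among
other things, a vector space over the field of fractions of the group ring of
any free abelian subgroup.

We classify the solutions of IHX with values in a generic module by induction
on $g$. Suppose that a loop is attached to a graph of rank $g-1$ which already
carries a root system. The dependence on the new loop can be expanded in the
differentials of the fundamental characters, and the term of a fundamental
character corresponds to attaching a leaf to the Dynkin diagram. Two loops can
be attached in either order. This forces the new diagram to be a Dynkin diagram
and its coefficient to be invariant under the new Weyl group.

One diagram, the affine diagram $\widetilde D_4$, survives this argument. We
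reduce its coefficient to a three-term relation over $SL_3(\Z)$. This relation
has no solutions, by the integrality of $L^2$-Betti numbers of congruence
subgroups.
\medskip

Several tools are borrowed. The description of legs by cohomology classes of
the graph is due to Rozansky~\cite{Ro}. The integrality theorem is that of
Farkas and Linnell~\cite{FL}, which rests on the work of L\"uck~\cite{Lu} and
Harris~\cite{Ha}. Our estimate for symmetric powers follows the method which
Fu~\cite{Fu}, building on Ardakov and Wadsley~\cite{AW}, used for $SL_2$.
\medskip

Section~2 collects the facts we need about root systems and group rings. In
Section~3 we define weight systems with coefficients and generic modules, and
state two theorems about them. They are proved in Sections~4 and~5. In
Section~6 we return to Vassiliev invariants and deduce the Main Theorem.
Section~7 contains applications.

\section{Preliminaries}

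Vector spaces and modules are over $\Q$ unless stated otherwise. Throughout,
$\La$ is a lattice of rank $g$, \ $\La_\Q=\La\otimes\Q$, and $\Gamma=GL(\La)$.
A \emph{covector} is a surjective homomorphism $c:\La\to\Z$.

\subsection{Root forms}

A \emph{root form} on $\La$ is a positive definite integral symmetric bilinear
form $T$ such that $\La$ is generated by its \emph{roots}, the vectors $\alpha$
with $T(\alpha,\alpha)=2$. The roots form a simply laced root system, and we
call $T$ \emph{irreducible} if this system is. We write $\fg_T$ for the
corresponding split semisimple Lie algebra, graded by $\La$ and endowed with the
invariant inner product inducing $T$. Nodes of Dynkin diagrams are numbered as
in~\cite{Bou}.

Let $c$ be a covector and let $T'$ be an irreducible root form on
$\La'=\ker c$. Denote its fundamental weights by $\omega_j\in\La'_\Q$ and its
fundamental representations by $V_j$. For a node $j$ and a point
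$\nu\in c^{-1}(1)-\omega_j$, extend $T'$ to a form $T$ on $\La$ by
$$
\nu\perp\La',\qquad T(\nu,\nu)=2-|\omega_j|^2 .
$$
The simple roots of $T'$ and the vector $-\nu-\omega_j$ form a basis of $\La$.
Its Gram matrix is the Cartan matrix of the diagram of $T'$ with a new leaf
attached at $j$. This is a Dynkin diagram exactly when $|\omega_j|^2<2$, and we
then call $j$ \emph{admissible}.

\begin{lem}\label{ext}
This construction is a bijection between the pairs $(j,\nu)$ with $j$
admissible and the irreducible root forms $T$ extending $T'$. For such a pair
$V_j$ is minuscule, and the roots of $T$ in $c^{-1}(1)$ are the vectors
$\nu+v$, where $v$ is a weight of $V_j$. Their root spaces form a
$\fg_{T'}$-module isomorphic to $V_j$.
\end{lem}

\begin{proof}
Let $T$ be an irreducible root form extending $T'$. Simple roots of $T'$ extend
to simple roots of $T$, so $T$ has a root in $c^{-1}(1)$. The orthogonal
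projection of any such root to $\La'_\Q$ is a nonzero weight of square length
less than $2$, hence minuscule. The minuscule weights in a coset of $\La'$ form
a single orbit of the Weyl group, and this orbit contains a single fundamental
weight. All the assertions follow.
\end{proof}

\subsection{Group rings of congruence subgroups}

Let $g\ge2$ and let $p$ be an odd prime. Put
$G=\ker(SL_g(\Z_p)\to SL_g(\Z/p))$ and $\Gamma(p)=\Gamma\cap G$. The Iwasawa
algebra $\Z_p[[G]]$ of $\Z_p$-valued measures on $G$ is a Noetherian domain
(Lazard; see~\cite{DDMS}, Ch.~7). Therefore it has a skew field of fractions.

\begin{thm}[\cite{Lu,Ha,FL}; see also~\cite{BLLS}]\label{atiyah}
Let $B$ be an $n\times n$ matrix over $\Q[\Gamma(p)]$. The von Neumann
dimension of its kernel on $\ell^2(\Gamma(p))^n$ equals its corank over the
skew field of fractions of $\Z_p[[G]]$. In particular, it is an integer.
\end{thm}

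Indeed, both numbers are the limit of the normalized dimensions of the kernels
of $B$ over the groups $\Gamma(p)/\Gamma(p^k)$. For the first this is L\"uck's
theorem, and for the second it is Harris's.

\section{Weight systems with coefficients}

\subsection{Marked graphs}

By a graph we mean a connected trivalent graph with a cyclic order at each
vertex. Loops and multiple edges are allowed. A \emph{marking} of $X$ is an
isomorphism $H^1(X;\Z)\to\La$. It assigns to each directed edge $e$ a
\emph{label} $\lambda_e\in\La$, the image of the class dual to $e$. Reversing
an edge changes the sign of its label, and the labels entering a vertex add up
to zero. A label vanishes exactly when the edge is a bridge. The group $\Gamma$
acts on isomorphism classes of marked graphs with finitely many orbits.

\begin{defn}
Let $M$ be a $\Gamma$-module. An \emph{$M$-valued weight system} is a
$\Gamma$-equivariant function $W$ from marked graphs to $M$ which satisfies the
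AS and IHX relations. The three graphs in an IHX relation have the same labels
on all edges except the one being changed. The space of these functions is
denoted by $\CW(\La,M)$.
\end{defn}

In rank one we regard the circle as the only graph, so that
$\CW(\Z,M)=M^{\{\pm1\}}$.

\subsection{Weight systems of root forms}

Let $T$ be a root form on $\La$. Put the tensor $([x,y],z)$ of $\fg_T$ at each
vertex of a marked graph $X$. Contract along the edges, keeping on each directed
edge $e$ only the component of degree $\lambda_e$. The resulting number $W_T(X)$
satisfies AS and IHX, and $W_{\gamma T}(\gamma X)=W_T(X)$ for
$\gamma\in\Gamma$. For the circle we put $W_T=1$.

The number $W_T(X)$ is nonzero if all labels are roots. It vanishes unless $T$
is irreducible and each label is a root or zero. Since the labels generate
$\La$, only finitely many $T$ have $W_T(X)\ne0$ for a given $X$.

Let $\CR(\La,M)$ be the space of $\Gamma$-equivariant functions from
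irreducible root forms on $\La$ to $M$. It is the sum of the spaces
$M^{\Aut T}$, with one $T$ for each Dynkin diagram with $g$ nodes. We obtain a
map
$$
\Sigma:\CR(\La,M)\to\CW(\La,M),\qquad(\Sigma a)(X)=\sum_TW_T(X)\,a(T).
$$

\subsection{Generic modules}

\begin{defn}
An $n\times n$ matrix over $\Q[\Gamma]$ is \emph{regular} if it is injective on
$\ell^2(\Gamma)^n$. A $\Gamma$-module $M$ is \emph{generic} if, for all $n$,
every regular $n\times n$ matrix acts bijectively on $M^n$.
\end{defn}

\subsection{Results}

Let $P_l=S^l(\La_\Q^*)$ be the space of homogeneous polynomials of degree $l$
on $\La_\Q$.

\begin{thm}\label{approx}
Let $g\ge2$. The kernel of a regular $n\times n$ matrix on $P_l^n$ has
dimension $O(l^{g-2})$.
\end{thm}

\begin{thm}\label{class}
If $M$ is generic, then $\Sigma:\CR(\La,M)\to\CW(\La,M)$ is an isomorphism.
\end{thm}

\section{Generic modules}

\subsection{First properties}

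\begin{lem}\label{generic}
Let $M$ be a generic $\Gamma$-module.

\textup{(i)} If $N\subset\Gamma$ is free abelian, then every nonzero element of
$\Q[N]$ acts bijectively on $M$.

\textup{(ii)} Let $\La=\La_1\oplus\La_2$ and let $E$ be a tensor power of
$(\La_1)^*_\Q$. Then $M\otimes E$ is a generic $GL(\La_1)$-module.
\end{lem}

\begin{proof}
For a subgroup $H\subset\Gamma$ the space $\ell^2(\Gamma)$ is a Hilbert sum of
copies of $\ell^2(H)$. So a matrix injective on $\ell^2(H)^n$ is regular. By
the Fourier transform this proves (i). It also reduces (ii) to the case
$\La_1=\La$, where we may assume $g\ge2$.

Let $\Omega$ be the space of bounded $\Q_p$-valued measures on the closure of
$\Gamma$ in $GL_g(\Z_p)$. A matrix $B$ over $\Q[\Gamma]$ is an endomorphism of
a free right $\Q[\Gamma(p)]$-module of finite rank. Hence, by
Theorem~\ref{atiyah}, $B$ is regular if and only if it is injective on
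$\Omega^n$. The action of $B$ on $(M\otimes E)^n$ is given by a larger matrix
$B^E$ which does not depend on $M$. Multiplication of $E$-valued measures by the
function $\gamma\mapsto\gamma|_E$ is an isomorphism of $\Gamma$-modules
$\Omega^{\dim E}\to\Omega\otimes E$. Thus $B^E$ is regular whenever $B$ is.
\end{proof}

\subsection{A three-term relation}

A \emph{superbase} of a lattice $L$ of rank three is a set of four generators
with zero sum, considered up to a simultaneous change of sign. A root form of
type $A_3$ on $L$ has roots $\pm\eps_r\pm\eps_s$, $r\ne s$, for an orthonormal
basis $\eps_1,\eps_2,\eps_3$ of $L_\Q$. Exactly three superbases consist of its
roots:
\begin{equation}\label{Sr}
S_r=\{\eps_r\pm\eps_s,\ -\eps_r\pm\eps_t\},\qquad\{r,s,t\}=\{1,2,3\}.
\end{equation}
Conversely, a superbase consists of roots for exactly three such forms. They
correspond to its partitions into two orthogonal pairs.

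\begin{prop}\label{three}
Let $\La=L\oplus L'$ with $L$ of rank three, and let $M$ be generic. Let
$\vartheta$ be an $SL(L)$-equivariant function from superbases of $L$ to $M$
such that $\vartheta(S_1)+\vartheta(S_2)+\vartheta(S_3)=0$ for every form of
type $A_3$. Then $\vartheta=0$.
\end{prop}

\begin{proof}
Fix a form and one of its superbases $S$. Their stabilizers in
$SL(L)=SL_3(\Z)$ have order $24$. Let $e_1$ be the averaging idempotent of the
stabilizer of $S$, and $e_2$ that of the stabilizer of the form. Then
$e_1\vartheta(S)=\vartheta(S)$ and $e_2\vartheta(S)=0$. So $\vartheta(S)$ is
killed by $Q+1-e_1$, where $Q=e_1e_2e_1$, and it suffices to prove that this
element is injective on $\ell^2(SL_3(\Z))$. Let $\kappa$ be the von Neumann
dimension of its kernel. This is the kernel of $Q$ on the image of $e_1$.

Superbases and forms are the vertices of a bipartite trivalent incidence graph,
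on whose edges $SL(L)$ acts transitively. It has no cycles of length four,
because two superbases of a form contain all its roots up to sign. The simple
random walk on this graph therefore returns after two steps with probability
$3/9$, and after four steps with probability $15/81$. Hence
$$
\tr e_1=\frac1{24},\qquad\tr Q=\frac1{24}\cdot\frac39,\qquad
\tr Q^2=\frac1{24}\cdot\frac{15}{81}.
$$
By the Cauchy--Schwarz inequality the rank of $Q$ is at least
$(\tr Q)^2/\tr Q^2=1/40$. Thus $\kappa\le1/24-1/40=1/60$.

On the other hand, $\kappa\cdot|SL_3(\Z/p)|$ is an integer for every odd prime
$p$, by Theorem~\ref{atiyah}. For $p=3$ and $p=5$ these orders are
$2^4\cdot3^3\cdot13$ and $2^5\cdot3\cdot5^3\cdot31$. So $48\kappa$ is an
integer, and $\kappa=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{approx}}

Extend scalars to $\Q_p$, with $p$ odd. The module $P_l$ is a summand of the
module induced from its restriction to $\Gamma(p)$. On the induced module a
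regular matrix acts by a matrix $B$ over $\Q[\Gamma(p)]$. By
Theorem~\ref{atiyah}, $B$ is invertible over the skew field of fractions of
$\Z_p[[G]]$. Clearing denominators gives $CB=\delta\cdot1$, where $C$ is a
matrix over $\Z_p[[G]]$ and $0\ne\delta\in\Z_p[[G]]$. So it is enough to bound
the kernel of $\delta$ on $P_l$.

\subsubsection{The measure $\delta$ does not kill all polynomials}
Suppose that
\begin{equation}\label{kills}
\int_Gf(\gamma^{-1}x)\,d\delta(\gamma)=0
\end{equation}
for all polynomials $f$ and all $x\in\Z_p^g$. By density this holds for all
continuous $f$. Let $\phi$ be a locally constant function on $\Z_p^g$, and let
$x_0\in\Z_p^g$. For $x$ close to $x_0$ we have
$\phi(\gamma^{-1}x)=\phi(\gamma^{-1}x_0)$ for all $\gamma$.
Applying~\eqref{kills} to $\phi f$, we see that the measure
$\phi(\gamma^{-1}x_0)\,\delta$ satisfies~\eqref{kills} for $x$ close to $x_0$.
The integral is a polynomial in $x$, so it vanishes for all $x$.

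Repeat this with $x_0$ running over a basis of $\Z_p^g$. We find that $\delta$
vanishes on every coset of every congruence subgroup of $G$. Thus $\delta=0$, a
contradiction.

\subsubsection{Differential operators}
Let $\DD$ be the $\Z_p$-algebra spanned by the operators $x^a\partial^b$ with
$|a|=|b|$, filtered by the order $|b|$. The Euler operator $\theta$ is central
in $\DD$. Over $\Z_p[\theta]$ the algebra $\DD$ is free on the monomials $m_i$
with $a_1b_1=0$. Exactly $(\dim P_k)^2$ of them have order at most $k$. They
form a basis of $\DD_l=\DD/(p,\theta-l)$. The associated graded ring of $\DD_l$
is a subring of $\mathbb{F}_p[x,\xi]/(\sum x_i\xi_i)$, which is a domain since
$g\ge2$.

If $\gamma^{-1}=1+pY$, then $\gamma$ acts on polynomials as
$\sum_b(p^{|b|}/b!)\,(Yx)^b\partial^b$. Here $p^{|b|}/b!$ is integral and tends
to zero. Hence $\delta$ acts by an element $\sum f_i(\theta)m_i$ of the
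$p$-adic completion of $\DD$. The $f_i$ lie in the Tate algebra
$\Q_p\langle\theta\rangle$ and tend to zero, and we have just seen that they
are not all zero.

The Tate algebra is a principal ideal domain. Write $f_i=fh_i$, where $f$
generates the ideal of all the $f_i$. Then $f$ has finitely many zeros in
$\Z_p$, the $h_i$ tend to zero, and finitely many $h_i$ generate the unit ideal.
So $\max_i|h_i(l)|_p$ is bounded away from zero, and only finitely many indices
$i$ can ever attain the maximum.

It follows that there is a number $k_0$ with the following property. For all
large $l$, the measure $\delta$ acts on $P_l$ as a nonzero multiple of an
element $D\in\DD$ whose image in $\DD_l$ is nonzero and has order at most
$k_0$. Here we use that monomials of order greater than $l$ kill $P_l$.

\subsubsection{Counting}
Let $A$ be the image of $\DD$ in $\End P_l$. It is a finitely generated
$\Z_p$-module which spans $\End P_l$. The space $A/pA$ is a quotient of $\DD_l$
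and is spanned by the elements of order at most $l$. Among these, the products
$m_iD$ with $m_i$ of order at most $l-k_0$ are linearly independent in $\DD_l$.
By Nakayama's lemma,
$$
\dim P_l\cdot\dim\ker(D|_{P_l})=\operatorname{rank}A/AD
\le(\dim P_l)^2-(\dim P_{l-k_0})^2 .
$$
So the kernel has dimension at most $2(\dim P_l-\dim P_{l-k_0})=O(l^{g-2})$.
\qed

\section{Proof of the classification}

In this section we prove Theorem~\ref{class} by induction on $g$.

For $g=1$ there is nothing to prove. For $g=2$, IHX expresses the dumbbell
through theta graphs. The labels of a marked theta graph $X$ are the roots of a
unique form $T$, of type $A_2$, and $T$ determines $X$ up to the cyclic orders.
So $a(T)=W(X)/W_T(X)$ defines the inverse of $\Sigma$.

From now on $g\ge3$, the theorem holds in smaller ranks, $M$ is generic, and
$W\in\CW(\La,M)$. In~\ref{ss:one} we attach to $W$ a family of coefficients
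which determine it. In~\ref{ss:two}--\ref{ss:five} we find relations among
them, and in~\ref{ss:end} we put these together.

\subsection{Circuits}

A \emph{circuit} in a marked graph is an embedded oriented circle. Its homology
class is a covector $c$, which takes the value $1$ on the labels of the circuit
and $0$ on all other labels. We denote the circuit by $c$ as well. The
half-edges which leave it are its \emph{stems}.

When a half-edge is attached to a directed edge, we always choose the cyclic
order so that, in a Lie algebra weight, the half-edge acts on the edge by $\ad$.
The IHX relation at an edge of a circuit then says that interchanging two
adjacent stems changes the value by that of the graph in which they are merged.

For $\lambda\in\ker c$ define $\tau_\lambda\in\Gamma$ by
$\tau_\lambda(y)=y+c(y)\lambda$. These elements form a free abelian group.

\begin{lem}\label{slide}
Consider a set of marked graphs with the circuit $c$ which is closed under
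interchanging and merging adjacent stems and under the $\tau_\lambda$. Let
$\Delta$ be an $M$-valued function on it which satisfies IHX along $c$ and
commutes with the $\tau_\lambda$. Suppose that $\Delta$ vanishes when $c$ has
fewer than $m$ stems. Then on graphs with $m$ stems $\Delta$ is invariant under
interchanges, and it vanishes unless all stems are bridges.
\end{lem}

\begin{proof}
The first assertion is IHX. Moving a stem with label $\lambda$ once around the
circuit transforms $X$ into $\tau_{\pm\lambda}X$. So
$(\tau_\lambda-1)\Delta(X)=0$. If $\lambda\ne0$, Lemma~\ref{generic}(i) gives
$\Delta(X)=0$.
\end{proof}

\begin{lem}\label{loops}
If $W$ vanishes on all graphs which have a loop edge, then $W=0$.
\end{lem}

\begin{proof}
By a branch of a graph we mean the graph itself or one side of a bridge.
Suppose $W\ne0$. Among the graphs with $W(X)\ne0$ choose one with a branch $Y$
of least first Betti number. Subject to this, let $Y$ have a circuit of least
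length. Interchanging and merging stems of this circuit leaves $Y$ a branch
with the same Betti number. By Lemma~\ref{slide} all the stems are bridges. A
stem other than the bridge defining $Y$ would cut off a smaller branch. So the
circuit has one stem, that is, it is a loop edge.
\end{proof}

\subsection{Attaching one loop}\label{ss:one}

Fix a covector $c$ and put $\La'=\ker c$. Let $X'$ be marked by $\La'$, let $e$
be a directed edge of $X'$, and let $\alpha\in c^{-1}(1)$. Form the graph
$X'(e,\alpha)$ by joining the middle of $e$, by a bridge, to a loop labelled
$\alpha$. For a root form $T$ we have
\begin{equation}\label{tadT}
W_T(X'(e,\alpha))=T(\alpha,\lambda_e)\,W_{T|\La'}(X')
\end{equation}
if $\alpha$ is a root and $T|\La'$ is a root form. Otherwise the value is zero.

By AS and IHX, $W(X'(e,\alpha))$ is a linear function of $\lambda_e$. For fixed
$\alpha$ it is therefore a weight system on $\La'$ with values in
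$M\otimes\La'^*$. This module is generic by Lemma~\ref{generic}(ii). By
induction there are unique $F(T',\alpha)\in M\otimes\La'^*$, indexed by the
irreducible root forms $T'$ on $\La'$, such that
\begin{equation}\label{defF}
W(X'(e,\alpha))=\sum_{T'}W_{T'}(X')\,F(T',\alpha)(\lambda_e).
\end{equation}
By uniqueness $F$ is $\Gamma$-equivariant, and $F(T',-\alpha)=-F(T',\alpha)$ by
AS. By Lemma~\ref{loops}, $F=0$ implies $W=0$.

\subsubsection{Expansion in characters}\label{expansion}
Let $\CE$ be the space of $M$-valued functions $f$ on the affine hyperplane
$c=1$ in $\La_\Q$ such that $f(y+\lambda)=\tau_\lambda f(y)$ for
$\lambda\in\La'$. The group ring of $\La'_\Q$ acts on $\CE$ by
$(z^vf)(y)=f(y-v)$. Each nonzero element of this ring divides a nonzero element
of $\Q[\La']$, so it acts bijectively by Lemma~\ref{generic}(i). Thus $\CE$ is
a vector space over the field of fractions $\KK$ of $\Q[\La'_\Q]$.

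Fix $T'$ and use it to identify $\La'_\Q$ with its dual. Extended by zero,
$F(T',\cdot)$ is an element of $\CE\otimes\La'_\Q$. Consider the differentials
of the fundamental characters
$$
d\chi_j=\sum_v\dim(V_j)_v\ z^v\otimes v\ \in\ \KK\otimes\La'_\Q .
$$
Order $\La'_\Q$ by a generic linear function positive on the simple roots. This
defines leading terms in $\KK$. The leading term of $d\chi_j$ is
$z^{\omega_j}\otimes\omega_j$, so the $d\chi_j$ form a basis over $\KK$. Hence
there is a unique expansion
\begin{equation}\label{defa}
F(T',\cdot)=\sum_jd\chi_j\cdot a_j,\qquad a_j\in\CE .
\end{equation}
By uniqueness, $a_j$ is supported on $c^{-1}(1)-\omega_j$.

If $j$ is admissible and $T$ corresponds to $(j,\nu)$ by Lemma~\ref{ext}, we
write $a(T,c)=a_j(\nu)$. These elements depend equivariantly on the pair
$(T,c)$. Passing to dual representations shows that $a(T,-c)=a(T,c)$.

\subsubsection{Injectivity of $\Sigma$}\label{inj}
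Let $W=\Sigma a$. By~\eqref{tadT} and Lemma~\ref{ext} we have $a(T,c)=a(T)$,
and $a_j=0$ if $j$ is not admissible. Every Dynkin diagram has a leaf, so every
irreducible $T$ occurs in some pair $(T,c)$. Thus $\Sigma$ is injective.

\subsection{Attaching two loops}\label{ss:two}

Let $g\ge4$ and $\La=\La''\oplus\Z\alpha\oplus\Z\beta$. Let $c,d$ be the
covectors which vanish on $\La''$ and are dual to $\alpha,\beta$. Attach loops
labelled $\alpha$ and $\beta$ to a graph marked by $\La''$, and compute $W$
by~\eqref{defF} and~\eqref{tadT} in two ways. By the injectivity of $\Sigma$
for $\La''$, we obtain for each irreducible root form $T''$ on $\La''$ and all
$x,y\in\La''$
\begin{equation}\label{sym}
\sum_{T_1}F(T_1,\alpha)(x)\,T_1(\beta,y)=
\sum_{T_2}F(T_2,\beta)(y)\,T_2(\alpha,x).
\end{equation}
Here $T_1$ runs over the irreducible root forms on $\ker c$ which extend $T''$
and have $\beta$ as a root. Similarly, $T_2$ runs over those on $\ker d$ which
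have $\alpha$ as a root.

Let $\alpha$ and $\beta$ vary in their cosets of $\La''$. Both sides
of~\eqref{sym} are equivariant for the free abelian group of these translations.
As in~\ref{expansion}, they have unique expansions in the products
$d\chi''_k\otimes d\chi''_i$, where $\chi''_k$ are the fundamental characters of
$T''$. The first factor refers to $(\alpha,x)$ and the second to $(\beta,y)$.

Call a node of $T'$ \emph{principal} if attaching a leaf to it is one of the
extensions
$$
A_{g-1}\subset A_g,\qquad D_{g-1}\subset D_g,\qquad
E_{g-1}\subset E_g\quad(6\le g\le8),
$$
where $D_3=A_3$ and $E_5=D_5$. Order the Dynkin diagrams with $g-1\ge4$ nodes
as follows: first $E_{g-1}$ (if $6\le g-1\le8$), then $D_{g-1}$, then
$A_{g-1}$.

\begin{prop}\label{vanish}
Let $g\ge5$ and let $T'$ be not of type $D_4$. Suppose that $F$ vanishes on all
forms whose type precedes that of $T'$. Then $a_j=0$ for all non-principal nodes
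$j$ of $T'$.
\end{prop}

\begin{proof}
Consider a summand $\La''\subset\La'$ of corank one on which $T'$ restricts to
an irreducible root form $T''$. Give $T''$ the induced positive roots. Call a
node of $T''$ \emph{forbidden} if attaching a leaf to it gives either a
non-Dynkin diagram or a type preceding that of $T'$.

By Lemma~\ref{ext}, the right-hand side of~\eqref{sym} contains no
$d\chi''_k\otimes d\chi''_i$ with $k$ forbidden. The coefficients of the
left-hand side with respect to the second factor are the restrictions
$F(T_1,\cdot)|_{\La''}$. Hence the expansion of $F(T',\cdot)|_{\La''}$, on any
coset of $\La''$, contains no forbidden $d\chi''_k$. Write the projection of
$d\chi_j$ to $\KK\otimes\La''_\Q$ as $\sum_kr_{jk}\,d\chi''_k$. Then
\begin{equation}\label{forb}
\sum_jr_{jk}\,a_j=0\qquad\text{for every forbidden $k$.}
\end{equation}

Principal nodes $j$ do not occur in~\eqref{forb}. Indeed, let $T$ be an
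extension of $T'$ at such a node. The restriction of $V_j$ to $\fg_{T''}$ is a
sum of minuscule and trivial representations. If the $k$-th fundamental
representation occurs, then $T''$ with a leaf attached at $k$ is a root
subsystem of $T$. But type $A$ has no subsystems of type $D$ or $E$, type $D$
has none of type $E$, and if $T$ has type $E$ then no type precedes that of
$T'$.

If $\beta_k$ is the simple root of $T''$ at $k$, comparison of leading terms
gives
$$
r_{jk}=z^{\omega_j-\omega''_k}\bigl(T'(\omega_j,\beta_k)+\text{lower terms}
\bigr).
$$
So it suffices to find, for each non-principal node $i$, a form $T''$ with a
forbidden simple root $\beta^i$, in such a way that the matrix
$T'(\omega_j,\beta^i)$, indexed by the non-principal nodes, is invertible. With
one exception we take for $\beta^i$ the simple root $\alpha_i$ of $T'$. Put
$n=g-1$.

\emph{Type $A_n$, $n\ge4$.} An interior node remains interior after one of the
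two ends is deleted. Interior nodes of $A_{n-1}$ are forbidden.

\emph{Type $D_n$, $n\ge5$.} Take the subsystem $D_{n-1}$ which omits the first
coordinate if $i\ge3$, and the one which omits the last coordinate if $i=2$. For
$n\ge6$ the root $\alpha_i$ is a node of $D_{n-1}$ other than the first. For
$n=5$ we have $i=2$ or $3$, and $\alpha_i$ is the central node of $D_4$. All
these nodes are forbidden.

\emph{Type $E_n$.} The non-principal nodes are the non-minuscule ones. Let $i_0$
be the node for which $\omega_{i_0}$ is the highest root $\theta$. Every other
non-minuscule node remains non-minuscule, hence forbidden, in one of the two
diagrams obtained by deleting the node $1$ or the node $n$. For $i_0$ take a
Weyl conjugate $T''$ of one of these two subsystems which contains $\theta$.
Then $\theta$ is the highest root of $T''$. As $T''$ has type $D$ or $E$, it is
a fundamental weight $\omega''_k$. The node $k$ is not admissible, and
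$\beta^{i_0}=\beta_k$ satisfies $T'(\omega_{i_0},\beta^{i_0})=1$.

In each case the matrix has determinant one.
\end{proof}

\begin{prop}\label{weyl}
Let $g\ge4$, let $T$ be not of type $D_4$, and let $T$ be an extension of
$T'=T|\ker c$ at a principal node. Suppose that $a_j=0$ for all non-admissible
nodes of $T'$. If $T$ has type $A_g$, suppose moreover that $a_j=0$ for all
interior nodes of $T'$. Then $a(T,c)$ is invariant under $\Aut T$.
\end{prop}

\begin{proof}
Choose simple roots of $T$ so that $c$ is the coefficient of a leaf $\alpha'$.
In each of the principal extensions under consideration, the neighbour $\beta$
of $\alpha'$ is a leaf of the diagram of $T'$. So the other simple roots span a
lattice $\La''$ with an irreducible root form $T''$. Let $s$ be the reflection
in $\alpha'$, and put $\alpha=\alpha'+\beta=s\beta$. Then $d=sc$.

Let $\nu_\alpha,\nu_\beta$ be the components of $\alpha,\beta$ orthogonal to
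$\La''$. The vector $\alpha-\nu_\alpha=\beta-\nu_\beta$ is a weight of a
minuscule representation with character $\chi''_k$. In~\eqref{sym} take the
coefficient of $d\chi''_k\otimes d\chi''_k$ at the point
$(\nu_\alpha,\nu_\beta)$. By~\eqref{defa}, Lemma~\ref{ext}, and the first
hypothesis, we get
$$
\sum_{\widetilde T}a(\widetilde T,c)=\sum_{\widetilde T}a(\widetilde T,d),
$$
where $\widetilde T$ runs over the root forms which agree with $T$ on $\ker c$
and on $\ker d$.

Such a form is determined by $\widetilde T(\alpha,\beta)\in\{1,0,-1\}$. The
value $1$ gives $T$. The value $-1$ gives a diagram containing a triangle, which
is impossible. The value $0$ gives the diagram of $T''$ with two leaves attached
to the same node. This is a Dynkin diagram only if $T$ has type $A_g$. In that
case it is $D_g$, and its terms vanish by the second hypothesis.

Thus $a(T,c)=a(T,d)=s\,a(T,c)$. The element $a(T,c)$ is also fixed by $-1$ and
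by the stabilizer of $c$ in $\Aut T$. Together with $s$ these generate $\Aut T$.
\end{proof}

\subsection{Graphs with a given circuit}

Ranks $3$, $4$, and $5$ require more relations. To obtain them we
extend~\eqref{defF} from loop edges to arbitrary circuits.

Let $T'$ be a root form on $\ker c$, now possibly reducible. Let $R$ be a tensor
product of fundamental representations, one for each simple factor of
$\fg_{T'}$. Let $\nu$ be a point such that the weights of $R$ lie in
$c^{-1}(1)-\nu$. For a marked graph $X$ with the circuit $c$, define
$W_{T',R,\nu}(X)$ in the same way as $W_T(X)$, except that an edge of the
circuit with label $\alpha$ carries the weight space $R_{\alpha-\nu}$. The stems
act by the representation $R$. This function satisfies IHX along the circuit and
at all edges disjoint from it.

If $T'$ is irreducible, $R=V_j$ with $j$ admissible, and $X$ has no bridges,
then $W_{T',R,\nu}(X)=W_T(X)$ for the form $T$ of Lemma~\ref{ext}.

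\begin{lem}\label{circuit}
There are elements $a(T',R,\nu)\in M$, equivariant under the stabilizer of $c$,
such that
$$
W(X)=\sum_{T',R,\nu}W_{T',R,\nu}(X)\,a(T',R,\nu)
$$
for all $X$ with the circuit $c$. For irreducible $T'$ we have
$a(T',V_j,\nu)=a_j(\nu)$.
\end{lem}

\begin{proof}
The sum is finite for each $X$. Suppose that $T'$ has $m$ simple factors and
$W_{T',R,\nu}(X)\ne0$. Each component of the complement of the circuit carries a
single factor, and every factor occurs because the labels off the circuit
generate $\ker c$. So the circuit has at least $m$ stems. If it has exactly $m$,
they are bridges, and the labels beyond them generate the $m$ irreducible
summands of $T'$.

We define the coefficients by induction on $m$, so that the difference $\Delta$
of the two sides vanishes on graphs with at most $m$ stems. Suppose this is
achieved for fewer than $m$ stems. By Lemma~\ref{slide} it remains to treat the
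graphs in which the circuit has a constant label $\alpha$ and is joined by
bridges to graphs $X_1,\dots,X_m$. These are marked by the summands of a
decomposition $\ker c=\La_1\oplus\dots\oplus\La_m$, and the order of the bridges
does not matter.

As a function of $X_i$, the difference $\Delta$ is a weight system on $\La_i$
with values in the generic module
$M\otimes\La_1^*\otimes\dots\otimes\La_m^*$. Apply the induction hypothesis of
the theorem to each $X_i$ in turn. This expands $\Delta$ uniquely in the
products $\prod W_{T_i}(X_i)$. Expand the coefficients, as functions of
$\alpha$, in the basis $d\chi_{j_1}\otimes\dots\otimes d\chi_{j_m}$. The result
is a unique expansion in the $W_{T',R,\nu}$ with $T'=\bigoplus T_i$ and
$R=\bigotimes V_{j_i}$. Uniqueness gives the equivariance. For $m=1$ this is the
construction~\eqref{defF}, \eqref{defa}.
\end{proof}

\subsubsection{The graph $K_{3,3}$}\label{K33}
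Let $L$ have rank three, and let $\rho=(\rho_1,\dots,\rho_4)$ be generators of
$L$ with zero sum. Define a graph $X_\rho$ marked by $L\oplus\Z\alpha$ as
follows. It has a circuit of length four with labels
$$
\alpha,\quad\alpha+\rho_1,\quad\alpha+\rho_1+\rho_2,\quad\alpha-\rho_4 .
$$
The stems $\rho_1,\rho_3$ meet at one vertex, the stems $\rho_2,\rho_4$ meet at
another, and these two vertices are joined by an edge. The underlying graph is
$K_{3,3}$. We fix its cyclic orders independently of $\rho$.

There are two root forms on $L$ for which all $\rho_i$ and $\rho_1+\rho_3$ are
roots. Both have type $A_3$:
$$
\text{(I)}\quad\rho_1\perp\rho_2,\ \rho_3\perp\rho_4;\qquad\qquad
\text{(II)}\quad\rho_1\perp\rho_4,\ \rho_2\perp\rho_3 .
$$
Suppose that $v$, $v+\rho_1$, $v+\rho_1+\rho_2$, $v-\rho_4$ are weights of one
minuscule representation. Then each of them has product $-1$ with the root added
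to it next. This forces
$$
v=-(\rho_1+\rho_2)/2\ \text{ in case (I)},\qquad
v=(\rho_4-\rho_1)/2\ \text{ in case (II)}.
$$
Both are unit vectors, so the representation is the six-dimensional one. By
Lemma~\ref{ext}, exactly two root forms $T_{\rm I},T_{\rm II}$ on
$L\oplus\Z\alpha$ have $W_T(X_\rho)\ne0$, and both have type $D_4$.

\begin{prop}\label{small}
Let $T$ have type $A_3$ or $D_4$. Then $a(T,c)$ does not depend on $c$, and so
it is invariant under $\Aut T$.
\end{prop}

\begin{proof}
The six pairs of roots of $A_3$ label the edges of a tetrahedron $X$. The
covectors $c$ for which $a(T,c)$ is defined are its oriented triangles. No other
form has these roots, and both nodes of $A_2$ are admissible. So
Lemma~\ref{circuit} gives $W(X)=W_T(X)\,a(T,c)$ for each triangle, with
$W_T(X)\ne0$.

For $D_4$ the covectors in question are the $24$ unit vectors of the dual
lattice, which form three orthonormal frames up to signs. It is enough to show
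that $D(T)=a(T,c)-a(T,d)$ vanishes when $c$ and $d$ belong to different frames.
Then $\La''=\ker c\cap\ker d$ has type $A_2$. Let $u_i$, $i\in\Z/3$, be the
weights of a three-dimensional representation of $A_2$. The roots of $T$ are
\begin{equation}\label{D4}
u_i-u_j\quad(i\ne j),\qquad\pm(x_r+u_i),
\end{equation}
where $x_1,x_2,x_3$ are orthogonal to $\La''$ and have zero sum, and
$c(x_1)=d(x_2)=0$.

For a bijection $\pi:\{1,2,3\}\to\Z/3$ consider the $3\times3$ array with rows
$$
\bigl(x_r+u_{\pi(r)+1},\ \ -x_r-u_{\pi(r)+2},\ \ u_{\pi(r)+2}-u_{\pi(r)+1}
\bigr).
$$
Its rows and columns add up to zero. So it marks $K_{3,3}$, and $c$, $d$ are
circuits of length four. Its entries are roots of $T$. They are also roots of
the form $T_\pi$ obtained from~\eqref{D4} by replacing $(x_r,u_i)$ with
$(x_r-u_{\pi(r)},-u_i)$. Thus $T$ and $T_\pi$ are the two forms of~\ref{K33}.
Apply Lemma~\ref{circuit} to $c$ and to $d$, and subtract. All nodes of $A_3$
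are admissible, so we find that $D(T_\pi)$ is a rational multiple of $D(T)$.

Repeat this starting from $T_\pi$, with a bijection $\pi'\ne\pi$. We arrive at
the form $\tau T$, where $\tau$ is the identity on $\La''$ and sends $x_r$ to
$x_r-u_{\pi(r)}+u_{\pi'(r)}$. The element $\tau\in\Gamma$ has infinite order
and fixes $c$ and $d$. So $\tau D(T)=D(\tau T)$ is a rational multiple of
$D(T)$. By Lemma~\ref{generic}(i), $D(T)=0$.
\end{proof}

\subsection{The diagram $\widetilde D_4$}\label{ss:five}

\begin{prop}\label{affine}
Let $g=5$ and let $T'$ have type $D_4$. Then the coefficient $a_2$ of the
central node vanishes.
\end{prop}

\begin{proof}
Write $\La=L\oplus\Z\alpha\oplus\Z\beta$, with dual covectors $c,d$. We keep
$\alpha$ fixed and let $\beta$ vary in its coset of $L$. As
in~\ref{expansion}, the translation equivariant functions on $\beta+L_\Q$ form a
vector space over the field of fractions of $\Q[L_\Q]$. All the functions below
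depend equivariantly on their data under $GL(L)$.

Let $T''$ be a form of type $A_3$ on $L$, with orthonormal basis $\eps_i$ as
in~\eqref{Sr}. By Lemma~\ref{ext}, its extensions $T_1$ of type $D_4$ to
$\ker c$ are indexed by the points $\mu\in\beta+\eps_1+L$. The vector $\beta$
is a root of $T_1$ exactly when $\beta-\mu=\pm\eps_i$ for some $i$. Let
$b_{T''}(\mu)$ be the value at $\alpha$ of the coefficient $a_2$ of $T_1$. Every
value of every central coefficient arises in this way for a suitable
decomposition of $\La$. So we have to prove that $b_{T''}=0$.

Replace the middle part of the edge $\alpha$ of $X_\rho$ by two parallel edges
labelled $\beta$ and $\alpha-\beta$. The resulting graph $X$ has the circuit $d$
of length two and the circuit $c$ of length six. We compute $W(X)$ by
Lemma~\ref{circuit} in two ways.

\emph{The circuit $d$.} Only the forms $T_{\rm I},T_{\rm II}$ on $\ker d$
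contribute. The circuit acts on the root space of degree $\alpha$ by a scalar.
Hence
\begin{equation}\label{shape}
W(X)=W_{T_{\rm I}}(X_\rho)\,H(T_{\rm I})+W_{T_{\rm II}}(X_\rho)\,H(T_{\rm II}),
\end{equation}
where $H(T)$ is a function of $\beta$ which depends on $T$ but not on $\rho$.

\emph{The circuit $c$.} Let $(T_1,R,\nu)$ contribute. Then $T_1|L$ is one of
the forms (I), (II), the vector $\beta$ is a root, and $T_1$ has type
$A_3+A_1$, $A_4$, or $D_4$. Let $R_0\subset R$ be the sum of the weight spaces
with weights in $\alpha-\nu+L$. It is a module over
$\fg_{T_1|L}=\mathfrak{sl}_4$. Up to a factor coming from the two vertices off
the circuit, $W_{T_1,R,\nu}(X)$ is the trace on $R_{\alpha-\nu}$ of the product
of root vectors
$$
e_{\rho_4}e_{\rho_3}e_{\rho_2}e_{\rho_1}\cdot e_\beta e_{-\beta}.
$$
If $R_0$ is trivial, the trace is zero. If $R_0$ is minuscule, then
$e_\beta e_{-\beta}$ acts on $R_{\alpha-\nu}$ by a scalar independent of
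$\rho$. By~\ref{K33}, these terms add up to an expression of the
shape~\eqref{shape}.

The only other possibility is that $T_1$ has type $D_4$, $R$ is the adjoint
representation, and $R_0=\mathfrak{gl}_4$. For orthogonal roots
$\sigma,\sigma'$ of $\mathfrak{sl}_4$, the operator
$\ad e_\sigma\ad e_{\sigma'}$ on $\mathfrak{gl}_4$ is
$y\mapsto-e_\sigma ye_{\sigma'}-e_{\sigma'}ye_\sigma$. It is nonzero only on the
two root spaces whose roots have product $-1$ with both $\sigma$ and $\sigma'$.

In case (I), the image of $\ad e_{\rho_2}\ad e_{\rho_1}$ therefore has weights
$-\rho_3,-\rho_4$. It is killed by $\ad e_{\rho_4}\ad e_{\rho_3}$, and the trace
is zero. In case (II), the middle pair requires
$\alpha-\nu+\rho_1\in\{\rho_1,\rho_4\}$. Since $\rho_4-\rho_1$ is not a weight,
$\nu=\alpha$. On the Cartan subalgebra the product of the four $\ad e_{\rho_i}$
is a nonzero multiple of $h\mapsto\rho_1(h)h_{\rho_4}$, and
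$\ad e_\beta\ad e_{-\beta}$ is a nonzero multiple of
$h\mapsto\beta(h)h_\beta$. So the weight equals
$\eta\,T_1(\rho_1,\beta)\,T_1(\rho_4,\beta)$, with a constant $\eta\ne0$
independent of $\rho$ and $T_1$.

\emph{Comparison.} Write the forms $T_{\rm I},T_{\rm II}$ as pairs $(T'',v)$,
where $T''$ is the restriction to $L$ and $v$ is the projection of $\alpha$ to
$L_\Q$. Choose the basis $\eps_i$ of the form (II) so that
$\rho_1=\eps_r-\eps_s$ and $\rho_4=\eps_r+\eps_s$. Put
$y_i=z^{\eps_i}+z^{-\eps_i}$. The two computations give functions $E(T'',v)$ of
$\beta$, independent of $\rho$, such that
\begin{equation}\label{Erel}
\eta_1E\Bigl(T''_{\rm I},-\frac{\rho_1+\rho_2}2\Bigr)
+\eta_2E(T''_{\rm II},\eps_s)=\eta\,(y_r-y_s)\,b_{T''_{\rm II}}.
\end{equation}
The nonzero numbers $\eta_1=W_{T_{\rm I}}(X_\rho)$ and
$\eta_2=W_{T_{\rm II}}(X_\rho)$ do not depend on $\rho$, since $GL(L)$ permutes
the quadruples $\rho$ transitively.

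Interchanging $\rho_2$ and $\rho_3$ affects only the first term
of~\eqref{Erel}, so it does not change that term either. The first term is also
symmetric in $\rho_1,\rho_2$ and in $\rho_3,\rho_4$, and it is unchanged when
$\rho$ is replaced by $(-\rho_3,-\rho_4,-\rho_1,-\rho_2)$. So it depends only on
the superbase $S=\pm\{\rho_1,\dots,\rho_4\}$. Denote it by $\eta_1\Theta(S)$. In
the notation~\eqref{Sr}, this says that $E(T'',\pm\eps_s)=\Theta(S_s)$ for every
$T''$. Thus~\eqref{Erel} becomes
$$
\eta_1\Theta(S_r)+\eta_2\Theta(S_s)=\eta\,(y_r-y_s)\,b_{T''}\qquad(r\ne s).
$$
Subtract the equation with $r$ and $s$ interchanged, and put
$\Theta'=\frac{\eta_1-\eta_2}{2\eta}\,\Theta$. We get
\begin{equation}\label{Theta}
\Theta'(S_r)-\Theta'(S_s)=(y_r-y_s)\,b_{T''}.
\end{equation}

Now put $\vartheta(S)=\prod_{\sigma\in S}(1-z^\sigma)^{-1}\,\Theta'(S)$. The
product does not depend on the sign of $S$, and
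$$
\prod_{\sigma\in S_r}(1-z^\sigma)=(y_r-y_s)(y_r-y_t).
$$
By~\eqref{Theta}, $\Theta'(S_r)$ is an affine function of $y_r$. Hence its
second divided difference $\vartheta(S_1)+\vartheta(S_2)+\vartheta(S_3)$
vanishes. Evaluate at any $\beta$ and apply Proposition~\ref{three}. We obtain
$\vartheta=0$. So $\Theta'=0$, and $b_{T''}=0$ by~\eqref{Theta}.
\end{proof}

\subsection{End of the proof of Theorem~\ref{class}}\label{ss:end}

It remains to prove that $\Sigma$ is surjective. Whenever $a(T,c)$ is known to
be invariant under $\Aut T$, it defines an element of $\CR(\La,M)$ supported on
the type of $T$, and we may subtract its image from $W$. By~\ref{inj}, this
makes $a(T,c)$ zero and changes only coefficients of extensions of the type of
$T$. We call this \emph{removing} the type of $T$. We have to reach $F=0$.

For $g=3$, remove $A_3$ by Proposition~\ref{small}. For $g=4$, remove $D_4$ by
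Proposition~\ref{small} and then $A_4$ by Proposition~\ref{weyl}. No other
coefficients exist in these ranks.

For $g\ge5$, take the types of $T'$ in the order of~\ref{ss:two}. Suppose that
$F$ vanishes on the preceding types. The non-principal coefficients of $T'$
vanish by Proposition~\ref{vanish}, or by Proposition~\ref{affine} if $T'$ has
type $D_4$. By Proposition~\ref{weyl} we can remove the types of the principal
extensions of $T'$. Then $F$ vanishes on the type of $T'$. It still vanishes on
the preceding types, since they are not subsystems of the types removed.

At the end $F=0$, and $W=0$ by Lemma~\ref{loops}.
\qed

\section{Vassiliev invariants and Lie algebras}

\subsection{Jacobi diagrams}

We recall some facts from~\cite{Ko,BN}. A Jacobi diagram is a graph with
univalent vertices (\emph{legs}) and cyclically oriented trivalent vertices. The
space $\CB^g_l$ is spanned by the connected diagrams with $l\ge1$ unlabelled
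legs and first Betti number $g$, modulo AS and IHX. In the language
of~\cite{HV}, it is the space of coinvariants of the symmetric group in the
genus $g$ part of the modular operad generated by the Lie operad.

The Kontsevich integral identifies the primitive Vassiliev invariants of framed
knots of order $n$, modulo lower order, with the dual of
$\bigoplus_{g+l-1=n}\CB^g_l$. Reversal of the orientation of the knot acts on
$\CB^g_l$ by $(-1)^l$.

Let $g\ge2$. A diagram in which two legs meet at a vertex vanishes by AS. Any
other diagram is a trivalent graph $X$ with legs attached to directed edges
$e_1,\dots,e_l$. Assign to it the product of the classes dual to these edges, an
element of $S^lH^1(X;\Q)$. The relations involving a leg say that legs on an
edge commute and that these classes satisfy the defining relations of $H^1(X)$.
So $\CB^g_l$ is the sum of the spaces $S^lH^1(X;\Q)$ modulo isomorphisms of
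graphs, AS, and IHX (see~\cite{Ro,MO}). Dually,
\begin{equation}\label{dual}
(\CB^g_l)^*=\CW(\La,P_l).
\end{equation}

Call a sequence of spaces \emph{small} if its dimensions are $O(l^{g-2})$, and a
sequence of linear maps small if its images are.

\begin{prop}\label{poly}
The maps $\Sigma:\CR(\La,P_l)\to\CW(\La,P_l)$ have small kernel and small
cokernel.
\end{prop}

\begin{proof}
For a sequence of vector spaces $U_l$, let $M$ be the $\Gamma$-module of
sequences of linear maps $U_l\to P_l$ modulo small ones. By
Theorem~\ref{approx}, a regular matrix has a two-sided inverse on $P_l^n$ modulo
small maps. So $M$ is generic and Theorem~\ref{class} applies to it.

Take $U_l=\CW(\La,P_l)$. Evaluation on graphs is an $M$-valued weight system, so
it equals $\Sigma a$ for some $a$. By averaging over the finite groups $\Aut T$
we can represent $a$ by linear maps $a_l:U_l\to\CR(\La,P_l)$. The map
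$1-\Sigma a_l$ becomes small after evaluation on any given graph. There are
finitely many orbits of marked graphs, so $1-\Sigma a_l$ is small. Hence the
cokernel of $\Sigma$ is small.

Now take $U_l=\ker\Sigma$. Evaluation on forms is an element of $\CR(\La,M)$
killed by $\Sigma$, so it is zero. There are finitely many orbits of forms, and
therefore $U_l$ is small.
\end{proof}

\subsection{Weight systems of Lie algebras}\label{ss:lie}

For an irreducible root form $T$ on $\La$ define
$$
\sigma_T:\CB^g_l\to S^l(\La_\Q)^{\Aut T},\qquad
\sigma_T(X,f)=\sum_\phi W_T(X,\phi)\,\phi(f).
$$
Here $f\in S^lH^1(X;\Q)$, and $\phi$ runs over the markings of $X$.
Under~\eqref{dual}, the transpose of $\sigma_T$ is $|\Aut T|$ times the
component of $\Sigma$ at $T$. By Proposition~\ref{poly}, the map $(\sigma_T)$,
with one $T$ of each type, has small kernel and small cokernel.

Let $\fg$ be a split simply laced simple Lie algebra of any rank, with root
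lattice $Q$. The polynomial $W_\fg(X,f)\in S^l(\fg)$ is obtained by contracting
structure tensors along the edges of the diagram. By Chevalley's theorem,
restriction to a Cartan subalgebra identifies $S^l(\fg)^{\Aut\fg}$ with the
invariants of the automorphism group of the root system in $S^l(Q_\Q)$. After
this restriction, decompose $\fg$ into homogeneous components on each edge. A
leg acts on a component by its degree, so
\begin{equation}\label{flows}
W_\fg(X,f)=\sum_{\phi:H^1(X;\Z)\to Q}w(X,\phi)\,\phi(f).
\end{equation}
The number $w(X,\phi)$ vanishes unless $\phi$ sends the class of each edge to a
root or to zero. If it is nonzero and $\phi$ is injective, then the pullback of
the inner product is an irreducible root form $T$, and $w(X,\phi)=W_T(X)$.

The kernel of $\phi$ is determined by the inner products of the images of the
edges. So only finitely many kernels occur in~\eqref{flows}, even when $\fg$
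varies. Consequently, the terms with non-injective $\phi$ vanish on a subspace
of $\CB^g_l$ of small codimension which does not depend on $\fg$.

\subsubsection{Proof of the Main Theorem}
Let $\fg=\fg_T$ have rank $g$. In~\eqref{flows} the bijective $\phi$ give
$\sigma_T$. The injective $\phi$ with a given proper image $Q_1\subset Q$ give
$\sigma_{T|Q_1}$, and the form $T|Q_1$ has larger determinant than $T$. Hence,
up to a small map, $(W_\fg)$ is the composition of $(\sigma_T)$ with a
unitriangular automorphism of $\bigoplus_TS^l(\La_\Q)^{\Aut T}$. So it has small
kernel and small cokernel.
\qed

\section{Applications}

\subsection{The number of primitive invariants}

An element of finite order in $\Gamma$ other than $\pm1$ has trace $O(l^{g-2})$
on $P_l$. Since $-1\in\Aut T$, the Main Theorem gives the following.

\begin{cor}
Let $g\ge2$. For even $l$,
$$
\dim\CB^g_l=c_g\,\frac{l^{g-1}}{(g-1)!}+O(l^{g-2}),\qquad
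c_g=\sum_\Phi\frac2{|\Aut\Phi|},
$$
where $\Phi$ runs over the irreducible simply laced root systems of rank $g$.
The invariants coming from simple Lie algebras form a subspace of
$(\CB^g_l)^*$ of relative codimension $O(1/l)$.
\end{cor}

The values $c_2=1/6$ and $c_3=1/24$ agree with the dimensions found
in~\cite{Da2,Da3}. The next ones are $c_4=29/2880$ and $c_5=11/5760$. For
$g\ge9$,
$$
c_g=\frac1{(g+1)!}+\frac1{2^{g-1}\,g!}\,.
$$

\subsection{Orientation}

\begin{cor}
For every $g\ge2$ and odd $l$ we have $\dim\CB^g_l=O(l^{g-2})$. Thus, among the
primitive Vassiliev invariants of loop order $g$ and order at most $n$, those
which change sign under reversal of orientation make up a fraction $O(1/n)$ of
the dimension.
\end{cor}

\begin{proof}
For odd $l$ the target of the map in the Main Theorem is zero.
\end{proof}

\subsection{Exceptional Lie algebras}

\begin{cor}
Let $\mathcal{C}^g_l\subset(\CB^g_l)^*$ be the span of the invariants coming
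from $\mathfrak{sl}_N$ and $\mathfrak{so}_{2N}$ for all $N$, and let $l$ be
even. If $g\ne6,7,8$, then $\mathcal{C}^g_l$ has codimension $O(l^{g-2})$. If
$g=6,7,8$, its codimension is
$$
\frac2{|\Aut E_g|}\cdot\frac{l^{g-1}}{(g-1)!}+O(l^{g-2}).
$$
\end{cor}

\begin{proof}
Root systems of types $A$ and $D$ have no subsystems of type $E$. So,
by~\ref{ss:lie}, $\mathcal{C}^g_l$ coincides up to small spaces with the span of
the functionals which factor through the maps $\sigma_T$ of types $A_g$ and
$D_g$. Now apply Proposition~\ref{poly}.
\end{proof}

For example, in the limit the two classical series miss $28/379$ of the
six-loop invariants, and $E_6$ supplies them.

\begin{thebibliography}{DDMS}

\bibitem[AW]{AW} K.~Ardakov, S.~Wadsley, Verma modules for Iwasawa algebras are
faithful, M\"unster J. Math. 7 (2014).

\bibitem[BN]{BN} D.~Bar-Natan, On the Vassiliev knot invariants, Topology 34
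(1995), 423--472.

\bibitem[BLLS]{BLLS} N.~Bergeron, P.~Linnell, W.~L\"uck, R.~Sauer, On the growth
of Betti numbers in $p$-adic analytic towers, Groups Geom. Dyn. 8 (2014).

\bibitem[Bou]{Bou} N.~Bourbaki, Groupes et alg\`ebres de Lie, Ch.~4--6, Hermann,
1968.

\bibitem[Da1]{Da2} O.~Dasbach, On the combinatorial structure of primitive
Vassiliev invariants, II, J. Combin. Theory Ser. A 81 (1998).

\bibitem[Da2]{Da3} O.~Dasbach, On the combinatorial structure of primitive
Vassiliev invariants, III: a lower bound, Commun. Contemp. Math. 2 (2000).

\bibitem[DDMS]{DDMS} J.~Dixon, M.~du Sautoy, A.~Mann, D.~Segal, Analytic pro-$p$
groups, 2nd ed., Cambridge Univ. Press, 1999.

\bibitem[FL]{FL} D.~Farkas, P.~Linnell, Congruence subgroups and the Atiyah
conjecture, Contemp. Math. 420 (2006).

\bibitem[Fu]{Fu} W.~Fu, Sharp bounds on multiplicities of Bianchi modular forms,
Ann. of Math. 200 (2024).

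\bibitem[Ha]{Ha} M.~Harris, $p$-adic representations arising from descent on
abelian varieties, Compositio Math. 39 (1979); correction, ibid. 121 (2000).

\bibitem[HV]{HV} V.~Hinich, A.~Vaintrob, Cyclic operads and algebra of chord
diagrams, Selecta Math. 8 (2002).

\bibitem[Kn]{Kn} J.~Kneissler, The number of primitive Vassiliev invariants up
to degree twelve, arXiv:q-alg/9706022.

\bibitem[Ko]{Ko} M.~Kontsevich, Vassiliev's knot invariants, Adv. Soviet Math.
16, Part 2 (1993).

\bibitem[Ku]{Ku} G.~Kuperberg, Odd Vassiliev invariants vanish at four loops,
arXiv:2608.11334.

\bibitem[Li]{Li} J.~Lieberum, On Vassiliev invariants not coming from semisimple
Lie algebras, J. Knot Theory Ramifications 8 (1999).

\bibitem[L\"u]{Lu} W.~L\"uck, Approximating $L^2$-invariants by their
finite-dimensional analogues, Geom. Funct. Anal. 4 (1994).

\bibitem[MO]{MO} D.~Moskovich, T.~Ohtsuki, Vanishing of 3-loop Jacobi diagrams
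of odd degree, J. Combin. Theory Ser. A 114 (2007).

\bibitem[Ro]{Ro} L.~Rozansky, A rationality conjecture about Kontsevich integral
of knots and its implications to the structure of the colored Jones polynomial,
Topology Appl. 127 (2003).

\bibitem[Vo]{Vo} P.~Vogel, Algebraic structures on modules of diagrams, J. Pure
Appl. Algebra 215 (2011), 1292--1339.

\end{thebibliography}

\end{document}
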